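# An elementary Bézout bound in every codimension for nonlinear partial differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known bounds for the orders and dimension polynomials of the components of a nonlinear algebraic PDE system grow like the Ackermann function. We show that this growth does not occur. For $n$ unknowns, order $r$ and $m$ derivations, characteristic sets of components have order at most a tower of $m-1$ exponentials in $O(n^2r^2)$, whatever the degrees. In codimension $c$, the typical differential dimension has a bound of tower height $c-1$, independent of $m$. We deduce that consistency of algebraic PDE is decidable in elementary time for each fixed $m$, and that the theories $\mathrm{DCF}_{0,m}$ have primitive recursive quantifier elimination, uniformly in $m$.

## 1. Introduction

Let $\mathbf k$ be a field of characteristic zero with a set $\Delta$ of $m\ge1$ commuting derivations. Let $F\subset\mathbf k\{y_1,\dots,y_n\}$ consist of differential polynomials of order at most $r$, where $r\ge1$. A *component* of $F$ is a prime $P$ minimal over the differential ideal $[F]$.

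Write the Kolchin polynomial of $P$, if nonzero, as $\sum_{i\le\tau}a_i\binom{t+i}{i}$ with $a_\tau\ne0$. Then $c=m-\tau$ is the *codimension* of $P$, and $a_\tau$ is its *typical differential dimension*. Informally, the general solution depends on $a_\tau$ functions of $\tau$ variables. Kolchin [Kol, IV.17] raised the problem of bounding $a_\tau$ in terms of the orders, as a differential analogue of Bézout's inequality.

Put $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. A bound is *elementary* if it is at most $\exp_j$ of its arguments for a fixed $j$.

### Previous results

* In codimension one, $a_\tau\le nr$. This is due to Ritt [R] for $m=1$ and to Kolchin [Kol, IV.17] in general.
* For **linear** systems with rational function coefficients, Grigoriev [G2] proved $a_\tau\le n(4m^2nr)^{2c\cdot4^{c-1}}$.
* For nonlinear systems, Kondratieva obtained an Ackermannian bound that depends on the degrees; see [Kon] and [LS, §1].
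* Building on Pierce [P], Gustavson and León Sánchez [GL] bounded the order of a characteristic set of $P$ by a number $C^n_{r,m}$, defined by
$$C^1_{0,m}=0,\qquad C^1_{r,m}=\mathrm{Ack}(m-1,C^1_{r-1,m}),\qquad C^n_{r,m}=C^1_{C^{n-1}_{r,m},\,m}.$$
Here $C^n_{r,2}=2^nr$, but $C^n_{r,3}$ is a tower of height $n$, and $C^1_{r,4}$ is a tower of height about $r$. The function is not primitive recursive in $m$. León Sánchez [LS] deduced degree-free bounds for all the $a_i$, and gave a sharper recursively defined bound for $a_\tau$.
* The bounds available for deciding consistency [GKOS, GKO, GL] are elementary for $m\le2$, non-elementary for each $m\ge3$, and Ackermannian in $m$. Elementary quantifier elimination for $m=1$ is due to Grigoriev [G1].

To my knowledge, it has been open whether these nonlinear problems admit elementary bounds for any fixed $m\ge3$, and whether they admit primitive recursive bounds when $m$ varies. We answer both questions affirmatively.

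### New results

Define
$$B_1=r,\qquad B_2=2^{(12nr)^2},\qquad B_c=2^{B_{c-1}^{3c}}\quad(c\ge3).$$
Induction gives $4(c+1)\log_2B_c\le\exp_{c-2}((42nr)^2)$ for $c\ge2$. Hence
$$B_c\le\exp_{c-1}\big((42nr)^2\big).$$

**Theorem 1.** *Let $P$ be a component of $F$.*

1. *For every orderly ranking, a characteristic set of $P$ has order at most $B_m$.*
2. *If $P$ has codimension $c\ge1$, then $a_\tau\le nB_c^{\,c}$.*

Part 1 controls the whole Kolchin polynomial, which is determined by the leaders of a characteristic set. Part 2 recovers Kolchin's bound when $c=1$.

**Theorem 2.** *There is an algorithm that, given $m$ and an existential formula of length $\ell$ in the language of rings with $m$ derivations, computes a quantifier-free formula equivalent to it in differentially closed fields of characteristic zero. It runs in time $\exp_{m+O(1)}(\ell)$, with an absolute implied constant.*

In particular, consistency and radical differential ideal membership over $\mathbb Q$ are decidable in this time. Eliminating one block of quantifiers at a time gives quantifier elimination and a decision procedure for $\mathrm{DCF}_{0,m}$ that are primitive recursive in $m$ and the formula jointly.

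I do not claim that the tower height is optimal. For $m=2$, and for $(m,n)=(3,1)$, the bound of [GL] is smaller than ours. Kondratieva [Kon] asks for a doubly exponential bound in all codimensions, and that stronger question is not settled here.

### Method

Like Golubitsky, Kondratieva, Ovchinnikov and Szanto [GKOS], we replace a Noetherian argument by a bound on the length of a chain whose growth at each step is controlled. Their chains are Dicksonian sequences, which really can have Ackermannian length.

We work with one derivation at a time, after inverting the operators in the derivations already treated. The chains then consist of vector spaces over a skew field, so their length is bounded by a dimension. Inverting operators loses all torsion information. A deformation argument (Proposition 8) shows that this loss is harmless even for nonlinear equations.

Partial localization was used for linear systems in [G2]. Formal perturbation of a generic solution goes back to Ritt [R] and Johnson [J2]. Our perturbations are modelled on WKB expansions.

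## 2. Three lemmas on linear operators

Let $Q$ be a skew field with a set $S$ of $c\ge1$ commuting derivations. The ring $Q[S]$ of differential operators is a Noetherian domain. Let $M$ be the free left $Q[S]$-module on $y_1,\dots,y_n$. The derivatives $\theta y_i$ form a $Q$-basis of $M$. Fix an orderly ranking of them.

The *leader* of a nonzero element is the highest derivative occurring in it. For a subspace $V$, let $\operatorname{ld}V$ be its set of leaders and $V_{\le t}$ its part of order at most $t$. A leader is *minimal* if it is not a proper derivative of another leader. Call a subspace $V\subset M_{\le K}$ *$K$-closed* if $\partial V_{\le K-1}\subset V$ for all $\partial\in S$.

The first lemma is a form of Buchberger's criterion.

**Lemma 3.** *Let $V$ be $K$-closed. Suppose that $c=1$, or that all minimal leaders of $V$ have order at most $K/2$.*

1. *The module $Q[S]V$ has the same minimal leaders as $V$, and $(Q[S]V)_{\le K}=V$.*
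2. *Let $\lambda$ be a $Q$-linear map from $V$ to a $Q[S]$-module $E$, with $\lambda\partial=\partial\lambda$ on $V_{\le K-1}$ for all $\partial\in S$. Then $\lambda$ extends $Q[S]$-linearly to $Q[S]V$.*

*Proof.* Let $\Gamma\subset M\oplus E$ be the graph of $\lambda$; for part 1 take $E=0$. For each minimal leader $w_i$, choose $\gamma_i\in\Gamma$ whose first component is monic with leader $w_i$. For each derivative $w$ of a minimal leader, choose one expression $w=\theta w_i$ and put $b_w=\theta\gamma_i$. The $b_w$ with $\operatorname{ord}w\le K$ form a basis of $\Gamma$.

We show by induction on $w=\theta w_i$ that every $\theta\gamma_i$ is a $Q$-combination of the $b_{w'}$ with $w'\le w$. Write $b_w=\theta'\gamma_l$. If $l=i$, there is nothing to prove. Otherwise $c\ge2$, so the least common derivative $w_0=\phi w_i=\phi'w_l$ has order at most $K$. Thus $\phi\gamma_i-\phi'\gamma_l$ lies in $\Gamma$ and is a combination of the $b_{w'}$ with $w'<w_0$. Apply the derivative operator taking $w_0$ to $w$, and use the induction hypothesis.

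So the $b_w$ span $Q[S]\Gamma$. Their first components have distinct leaders. Hence $Q[S]\Gamma$ is a graph, and both claims follow. ∎

**Lemma 4.** *Let $Q'$ be the skew field of fractions of $Q[\partial]$, and let $Z$ be a basis of a free $Q[\partial]$-module of rank $\nu$. Let $U\subset Q'Z$ be spanned over $Q'$ by a set $\mathcal G\subset Q[\partial]Z$ of vectors of order at most $h$. For every $W\subset Z$, the space $U\cap Q'W$ is spanned by vectors that are $Q$-combinations of the $\partial^av$ with $v\in\mathcal G$ and $a\le(\nu-1)h$.*

*Proof.* Choose a basis $v_1,\dots,v_p\in\mathcal G$ of $U$. Let $\pi$ be the projection to the coordinates outside $W$. Renumber so that $\pi v_1,\dots,\pi v_e$ is a basis of $\pi U$, and choose $e$ coordinates onto which $\pi U$ projects injectively.

For $l>e$, we seek operators $a_1,\dots,a_e,a_l$ of order at most $eh$ such that $a_lv_l+\sum_{i\le e}a_iv_i$ vanishes in those $e$ coordinates. This gives $e(eh+h+1)$ homogeneous linear equations over $Q$ in $(e+1)(eh+1)$ unknowns, so there is a nonzero solution. The resulting vector lies in $\ker\pi$, and necessarily $a_l\ne0$. These $p-e$ vectors form a basis of $U\cap Q'W$. Finally, $e<l\le\nu$. ∎

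The next lemma adapts Dubé's argument [D] to skew coefficients. We use Gotzmann's regularity theorem [BH, Theorem 4.3.2] in the following form. Let $J\subset\mathbb N^{c+1}$ be upward closed. There are integers $s\ge 0$ and $c+1\ge a_1\ge\dots\ge a_s\ge0$ such that, for large $t$,
$$\#\{\beta\notin J:|\beta|\le t\}=\sum_{j=1}^s\binom{t+a_j-(j-1)}{a_j},\tag{2.1}$$
and all minimal elements of $J$ have degree at most $s$. To obtain this form, extend the monomial ideal of $J$ to one more variable, which makes it saturated.

**Lemma 5.** *Let $U\subset M_{\le H}$ be a subspace, with $H\ge1$. Let $U_t$ be the span of the $\theta U$ with $\operatorname{ord}\theta\le t-H$. Put $G=(H+n)^{2^{c+1}}$. Then every minimal leader of $Q[S]U$ belongs to $\operatorname{ld}U_G$.*

*Proof.* Define upward closed subsets of $\mathbb N\times\mathbb N^c$ by
$$J_i=\{(a,\alpha):\partial^\alpha y_i\in\operatorname{ld}U_{a+|\alpha|}\}.$$
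It suffices to bound the degrees of their minimal elements by $G$.

Choose a basis $f_1,\dots,f_e$ of $U$. Order pairs $(l,\alpha)$ first by $l$ and then degree-lexicographically by $\alpha$. Let $J'_l$ consist of those $(a,\alpha)$ for which $\partial^\alpha f_l$ is a combination of the $\partial^\beta f_{l'}$ with $(l',\beta)<(l,\alpha)$ and $|\beta|\le a+|\alpha|$. Differentiating such a relation shows that $J'_l$ is upward closed.

Let $h_J(t)$ count the points of degree $t$ outside $J$. Then
$$\sum_i h_{J_i}(t)=n\binom{t+c}{c}-\dim U_t,\qquad \sum_l h_{J'_l}(t-H)=\dim U_t.$$
Add these identities, take partial sums, apply (2.1), and pass to generating functions. We obtain
$$\sum\frac{z^p}{(1-z)^{a+1}}\equiv\frac{n}{(1-z)^{c+2}}\pmod{\mathbb Q[z]}.\tag{2.2}$$
The sum runs over all terms of all the representations (2.1). The $j$-th term of a representation has $a=a_j$, and $p=j-1$ or $p=H+j-1$.

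Let $\sigma_b$ be the total number of terms with $a\ge b$. A term with exponent $a$ has $p\le H+\sigma_a$. Put $X_b=(H+n)^{2^{c+1-b}}$. We prove $H+\sigma_b\le X_b$ by descending induction. The highest pole in (2.2) gives $\sigma_{c+1}=n$. For $b\le c$, the coefficient of $(1-z)^{-b-1}$ gives
$$\sigma_b-\sigma_{b+1}\le\sum_{\text{terms with }a>b}\binom p{a-b}\le\sigma_{b+1}X_{b+1},$$
because $X_a^{a-b}\le X_{b+1}$ for $a>b$. Hence $H+\sigma_b\le(1+\sigma_{b+1})X_{b+1}\le X_b$.

Thus every representation has at most $\sigma_0\le G$ terms, and Gotzmann's theorem finishes the proof. ∎

## 3. Linearization and deformation

Fix a component $P$ of $F$. Let $\mathcal O=\mathbf k\{y\}_P$, with maximal ideal $\mathfrak m$ and residue field $L$. Let $u\in L^n$ be the image of $y$. Minimality of $P$ means that
$$\mathfrak m=\sqrt{[F]\mathcal O}.\tag{3.1}$$

Let $Y$ be the set of all derivatives of the $y_i$. Put $D=L[\Delta]$, and let $\Omega$ be the free $D$-module on $y_1,\dots,y_n$. For $g\in\mathcal O$, define
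$$dg=\sum_{w\in Y}\frac{\partial g}{\partial w}(u)\,w\in\Omega.$$
The map $d$ commutes with $\Delta$, and $d(ag)=a(u)\,dg$ for $g\in\mathfrak m$. So $N=d\mathfrak m$ is a $D$-submodule, and $\Omega/N$ is the module of Kähler differentials $\Omega_{L/\mathbf k}$.

In characteristic zero, elements of $L$ are algebraically independent exactly when their differentials are linearly independent. This has two standard consequences.

* For finite $W\subset Y$, let $\mathcal O_W$ be the localization of $\mathbf k[W]$ at $P\cap\mathbf k[W]$. It is a regular local ring. Its maximal ideal is generated by elements whose differentials form a basis of $N\cap LW$.
* A derivative $w$ lies in $\operatorname{ld}N$ exactly when $w(u)$ is algebraic over the field generated over $\mathbf k$ by the lower derivatives of $u$. Hence the minimal leaders of $N$ are the leaders of a characteristic set of $P$; compare [Kol, II.12].

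### Localization

For a partition $\Delta=S\sqcup T$, put $D_T=L[T]$ and let $Q_T$ be its skew field of fractions. The derivations in $S$ act on the coefficients of $D_T$ and extend to $Q_T$.

For any $D$-module $M$, the localization $Q_T\otimes_{D_T}M$ is a $Q_T[S]$-module. The kernel of $M\to Q_T\otimes M$ is the $D_T$-torsion of $M$, which is therefore a $D$-submodule. Write $\Omega_T$ and $N_T$ for the localizations of $\Omega$ and $N$. The module $\Omega_T$ is free over $Q_T[S]$ on $y_1,\dots,y_n$. For $\partial\in S$, the skew field $Q_{T\cup\{\partial\}}$ is the fraction field of $Q_T[\partial]$.

### Clean ideals

A *$T$-filtration* is a chain $\mathfrak m=\mathfrak a_1\supset\mathfrak a_2\supset\cdots$ of $\Delta$-stable ideals such that $\mathfrak m\mathfrak a_j\subset\mathfrak a_{j+1}$ and each $D$-module $E_j=\mathfrak a_j/\mathfrak a_{j+1}$ is $D_T$-torsion-free.

An ideal $I\subset\mathfrak m$ is *$T$-clean* if, for every $T$-filtration and every $j$,
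$$I\subset\mathfrak a_j,\quad g\in I,\quad dg=0\quad\Longrightarrow\quad g\in\mathfrak a_{j+1}.$$
Informally, the leading error of an approximate solution of $I$ depends only on the linear parts of the equations. We record three observations.

* If $T\subset T'$, every $T'$-filtration is a $T$-filtration. So $T$-clean implies $T'$-clean.
* An ideal generated by elements $g_i\in\mathfrak m$ with $L$-independent differentials is clean for every $T$. Indeed, $d(\sum a_ig_i)=0$ forces all $a_i\in\mathfrak m$.
* If $I$ is $T$-stable and $T$-clean, and $I\subset\mathfrak a_j$, then $dg\mapsto[g]$ is a well-defined $D_T$-linear map $dI\to E_j$. It localizes to a $Q_T$-linear map
$$\lambda:Q_T\,dI\longrightarrow Q_T\otimes E_j.\tag{3.2}$$

**Lemma 6.** *Let $I$ be $T$-stable and $T$-clean, and let $S_0\subset S$. Suppose that every map (3.2) extends $Q_T[S_0]$-linearly to $Q_T[S_0]\,dI$. Then the $(T\cup S_0)$-stable ideal generated by $I$ is $T$-clean.*

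*Proof.* Suppose that this ideal lies in $\mathfrak a_j$. Its elements have the form $g=\sum a_i\theta_ig_i$, with $g_i\in I$ and $\theta_i$ monomials in $S_0$. The extension of $\lambda$ sends $dg=\sum a_i(u)\theta_i\,dg_i$ to $\sum a_i(u)\theta_i[g_i]=[g]$. Since $E_j$ embeds in its localization, $dg=0$ implies $g\in\mathfrak a_{j+1}$. ∎

**Lemma 7.** *For each $T\subset\Delta$, there is a differential domain $A\supset L$ and a differential structure on $A[[\varepsilon]]$, acting term by term and preserving each $A\varepsilon^j$, with the following properties for $j\ge1$.*

1. *The $D$-module $A\varepsilon^j$ is injective and $D_T$-torsion-free.*
2. *If an element of a $D$-module $M$ is not $D_T$-torsion, then some $D$-linear map $M\to A\varepsilon^j$ is nonzero on it.*

*Proof.* Let $C=L(\xi_\partial:\partial\in T)((\eta))$. The derivations in $T$ act coefficientwise, and the indeterminates $\xi_\partial,\eta$ are constants. Put $A=C[[x_\partial:\partial\in S]]$. Let $T$ act on coefficients, and let $\partial\in S$ act as the $C$-linear partial derivative in $x_\partial$. Embed $L$ in $A$ by the Taylor map
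$$a\longmapsto\sum_{\alpha\in\mathbb N^S}(\partial^\alpha a)\,x^\alpha/\alpha!.$$
Set $\partial\varepsilon=\xi_\partial\eta^{-1}\varepsilon$ for $\partial\in T$, and $\partial\varepsilon=0$ for $\partial\in S$. These derivations commute.

Let $q\in D_T$ be nonzero, of order $e$ and with principal symbol $\sigma$. On $C\varepsilon^j$, identified with $C$, it acts as
$$\eta^{-e}\big(j^e\sigma(\xi)+\eta q'\big),$$
where $q'$ commutes with $\eta$ and does not lower $\eta$-adic order. Since $j^e\sigma(\xi)\ne0$, a geometric series inverts this operator. Thus $C\varepsilon^j$ is a $Q_T$-vector space.

For any $D$-module $M$, evaluation at $x=0$ gives
$$\operatorname{Hom}_D(M,A\varepsilon^j)\cong\operatorname{Hom}_{D_T}(M,C\varepsilon^j)=\operatorname{Hom}_{Q_T}(Q_T\otimes M,C\varepsilon^j).$$
The inverse of the first map sends $\mu$ to $\omega\mapsto\sum_\alpha\mu(\partial^\alpha\omega)x^\alpha/\alpha!$. The last functor is exact and detects non-torsion elements. This proves injectivity and part 2.

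If an element of $A\varepsilon^j$ is $D_T$-torsion, so are all its $S$-derivatives. Their values at $x=0$ then vanish, so the element is zero. ∎

**Proposition 8.** *Let $J\subset\mathfrak m$ be a $\Delta$-stable, $T$-clean ideal containing $F$. Then $Q_T\,dJ=N_T$.*

*Proof.* Call a differential $\mathbf k$-homomorphism $\varphi:\mathcal O\to A[[\varepsilon]]$ a *deformation* if it reduces modulo $\varepsilon$ to $\mathcal O\to L\subset A$. Any choice of values $\varphi(y_i)\equiv u_i$ defines one. If $\mu:\Omega\to A\varepsilon^j$ is $D$-linear, with $j\geq 1$, let $\varphi+\mu$ be the deformation with values $\varphi(y_i)+\mu(y_i)$. Taylor's formula gives
$$(\varphi+\mu)(g)\equiv\varphi(g)+\mu(dg)\pmod{\varepsilon^{j+1}}.\tag{3.3}$$

Suppose that $f\in\mathfrak m$ and $df\notin Q_T\,dJ$. By Lemma 7 there is a $D$-linear map $\mu_1:\Omega\to A\varepsilon$ that kills $dJ$ but not $df$. Adding it to the constant deformation gives $\varphi$ with
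$$\varphi(J)\equiv0,\qquad\varphi(f)\not\equiv0\pmod{\varepsilon^2}.$$

Suppose now that $\varphi(J)\equiv0\pmod{\varepsilon^j}$, with $j\ge2$. The ideals $\mathfrak a_i=\varphi^{-1}(\varepsilon^iA[[\varepsilon]])$ form a $T$-filtration, because $\mathfrak a_i/\mathfrak a_{i+1}$ embeds in $A\varepsilon^i$. Since $J$ is clean,
$$dg\longmapsto-\varphi(g)\bmod\varepsilon^{j+1}$$
is a well-defined $D$-linear map $dJ\to A\varepsilon^j$. Extend it by injectivity to $\mu_j$ on $\Omega$. By (3.3), the deformation $\varphi+\mu_j$ kills $J$ modulo $\varepsilon^{j+1}$.

The successive corrections converge to a deformation that kills $J$ but not $f$. By (3.1), a power of $f$ lies in $J$. This is impossible, since $A[[\varepsilon]]$ is a domain. ∎

## 4. Frames and the proof of Theorem 1

For $\Delta=S\sqcup T$, let $Y^S_K$ be the set of $S$-derivatives of the $y_i$ of order at most $K$. We write $Y_K$ when $S=\Delta$.

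**Definition.** Let $K\ge r$. An *$(S,K)$-frame* is a family of $T$-stable, $T$-clean ideals $I_W\subset\mathfrak m$, indexed by the subsets $W\subset Y^S_K$, satisfying the conditions below. Put $V_W=Q_T\,dI_W$, and call $V=V_{Y^S_K}$ the *space* of the frame.

* **(F1)** $I_W$ increases with $W$. If $W\subset Y^S_{K-1}$ and $\partial\in S$, then $\partial I_W\subset I_{W\cup\partial W}$.
* **(F2)** $V_W=V\cap Q_TW$ for every $W$.
* **(F3)** $F\subset I_{Y^S_r}$.

For every $K\ge r$, the ideals $(P\cap\mathbf k[W])\mathcal O$ form a $(\Delta,K)$-frame. We call it *canonical*.

Suppose that $W\cup\partial W\subset W'\subset Y^S_K$, and let $\lambda$ be a map (3.2) for $I_{W'}$. Writing elements of $V_W$ as $\sum q_i\,dg_i$ with $g_i\in I_W$, we get from (F1) and the Leibniz rule that
$$\partial V_W\subset V_{W'},\qquad\lambda\partial=\partial\lambda\ \text{ on }V_W.\tag{4.1}$$
Together with (F2), this shows that $V$ is $K$-closed.

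**Lemma 9.** *If the space $V$ of an $(S,K)$-frame satisfies the hypothesis of Lemma 3, then $Q_T[S]V=N_T$. Moreover, $V=(N_T)_{\le K}$, and $V$ and $N_T$ have the same minimal leaders.*

*Proof.* By (4.1) and Lemmas 3 and 6, the $\Delta$-stable ideal generated by $I_{Y^S_K}$ is $T$-clean. It contains $F$. Apply Proposition 8 and then Lemma 3(1). ∎

The next lemma is the chain argument. It moves one derivation from $S$ to $T$ at the cost of one exponential.

**Lemma 10.** *Let $|S|=c\ge1$, $\partial\in S$ and $k\ge r$. Put*
$$S'=S\setminus\{\partial\},\quad T'=T\cup\{\partial\},\quad\nu=n\binom{k+c-1}{c-1},\quad H=k+r\nu^{\nu+1}.$$
*Given an $(S,K)$-frame with $K\ge H$ and space $V$, there is an $(S',k)$-frame whose space lies in $Q_{T'}V_{\le H}$.*

*Proof.* Put $Z=Y^{S'}_k$, so that $|Z|=\nu$. For $W\subset Z$, write
$$W(h)=\{\partial^aw:w\in W,\ 0\le a\le h\}.$$
The spaces
$$U_i=Q_{T'}V_{Z(r\nu^i)}\qquad(0\le i\le\nu+1)$$
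form an increasing chain in the $\nu$-dimensional space $Q_{T'}Z$. Hence $U_i=U_{i+1}$ for some $i\le\nu$. Call this space $U$, and put $h=r\nu^{i+1}$.

Let $I'_W$ be the $T'$-stable ideal generated by $I_{W(h)}$. We check that these ideals form a frame. Its space is $U$, which lies in $Q_{T'}V_{\le H}$.

*Cleanness.* Regard $V_{W(h)}$ as a subspace of the free $Q_T[\partial]$-module on $W$. By (F2), its part of $\partial$-order at most $h-1$ is $V_{W(h-1)}$. By (4.1), Lemma 3 applies with the single derivation $\partial$. Lemma 6 now shows that $I'_W$ is $T$-clean, hence $T'$-clean.

*(F1) and (F3).* Condition (F1) is inherited because the derivations commute. Condition (F3) holds because $Y^S_r\subset Y^{S'}_r(h)$.

*(F2).* We have $Q_{T'}\,dI'_W=Q_{T'}V_{W(h)}\subset U\cap Q_{T'}W$. Conversely, $U=U_i$ is spanned by $V_{Z(r\nu^i)}$. By Lemma 4 and (4.1), the space $U\cap Q_{T'}W$ is spanned by elements of $V_{Z(h)}$. These elements lie in $V\cap Q_TW(h)=V_{W(h)}$. ∎

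**Proposition 11.** *Let $|S|=c\ge1$ and $K\ge2B_c$. The space $V$ of every $(S,K)$-frame satisfies*
$$Q_T[S]V=N_T,\qquad V=(N_T)_{\le K}.$$
*Its minimal leaders, for any orderly ranking, are those of $N_T$ and have order at most $B_c$.*

*Proof.* If $c=1$, apply Lemma 9 both to the frame and to its restriction to the subsets of $Y^S_r$.

Let $c\ge2$, and write $Q=Q_T$. Put $k=2B_{c-1}$, take $\nu$ and $H$ from Lemma 10, and put $G=(H+n)^{2^{c+1}}$.

*Step 1: $cG\le B_c$.* Since $\nu\ge\max(3,k+n,r+1)$, we have $H+n\le\nu^{\nu+2}\le2^{\nu^2}$. Thus $\log_2(cG)\le2^{c+2}\nu^2$. For $c=2$, we have $\nu\le3nr$, so this is at most $(12nr)^2$. For $c\ge3$, we have $\nu\le n(3B_{c-1})^{c-1}$, so it is at most $18^cB_{c-1}^{2c}\le B_{c-1}^{3c}$. In particular, $H\le G\le K$.

*Step 2: the module $N'=Q[S]V_{\le H}$ has finite $Q$-codimension in $N_T$.* Fix $\partial\in S$ and apply Lemma 10. By induction, the space of the resulting frame generates $N_{T'}$ over $Q_{T'}[S']$. Hence $Q_{T'}N'=N_{T'}$. In other words, $N_T/N'$ is a torsion $Q[\partial]$-module.

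This holds for every $\partial\in S$. So each $\omega\in N_T/N'$ is killed by a monic operator in $Q[\partial]$, of some order $e_\partial$, for every $\partial$. By induction on total order, $Q[S]\omega$ is spanned by the derivatives of $\omega$ in which each $\partial$ has exponent less than $e_\partial$. Since $N_T/N'$ is finitely generated, it is finite-dimensional.

*Step 3: the leaders.* By Step 2, the set $X=\operatorname{ld}N_T\setminus\operatorname{ld}N'$ is finite. By Lemma 5, the minimal leaders of $N'$ have order at most $G$.

Suppose that some $\partial$ has exponent at least $G$ in some $w\in X$. If $\partial^aw$ were a derivative of a minimal leader of $N'$, then $w$ would be one too. So $\partial^aw\in X$ for all $a$, contradicting finiteness. Hence every element of $X$ has order less than $cG$.

Since $V$ is $K$-closed, Lemma 5 also gives
$$\operatorname{ld}N'\cap Y^S_K\subset\operatorname{ld}V\subset\operatorname{ld}N_T.$$
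A minimal leader of $V$ is therefore either a minimal leader of $N'$ or an element of $X$. Its order is at most $cG\le B_c\le K/2$. Lemma 9 finishes the proof. ∎

**Proof of Theorem 1.** For part 1, apply Proposition 11 to the canonical frame. The minimal leaders of $N$ are the leaders of a characteristic set of $P$.

For part 2, we use Kolchin's normalization theorem [Kol, II.13, Theorem 7]. After an invertible linear change of $\Delta$ over the constants of $\mathbf k$, there is a subset $T$ of $\tau$ derivations such that $L$ is a finitely generated $T$-differential extension of $\mathbf k$, of $T$-transcendence degree $a_\tau$. Such a change preserves orders and components.

The $T$-transcendence degree equals the $D_T$-rank of $\Omega_{L/\mathbf k}$ [J1]. Thus
$$a_\tau=\dim_{Q_T}\Omega_T/N_T.$$
Repeated use of Lemma 10 on a sufficiently long canonical frame gives an $(S,2B_c)$-frame, where $S=\Delta\setminus T$. So the minimal leaders of $N_T$ have order at most $B_c$.

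The non-leaders form a basis of $\Omega_T/N_T$, so there are finitely many. Hence, for each $i$ and each $\partial\in S$, some $\partial^ay_i$ with $a\le B_c$ is a leader. There are therefore at most $nB_c^{\,c}$ non-leaders. ∎

## 5. Quantifier elimination

An order bound alone does not give an algorithm, because degrees must be bounded too. We bound them by a second chain argument. It uses the fact that Proposition 11 holds for every frame.

Put $K=2B_m$ and $\nu=|Y_K|\geq 3$. Let $z$ be a finite tuple of differential indeterminates, to be used as parameters. The *size* of a polynomial in $\mathbb Z\{z\}[Y_K]$ is the maximum of its total degree, its order in $z$, and the binary logarithm of the sum of the absolute values of its coefficients.

Fix values $a$ in $\mathbf k$ for $z$. A polynomial over $\mathbf k$ is *$\delta$-small* if it arises by substituting $z=a$ in a polynomial of size at most $\delta$. We allow one auxiliary algebraic variable in this definition. All implied constants below are absolute, and $\delta\ge2$.

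**Lemma 12.** *Let $g_1,\dots,g_s,J$ be $\delta$-small polynomials in at most $\nu+1$ variables, and let $W$ be a subset of the variables.*

1. *Suppose that the projection of $\{g_1=\dots=g_s=0,\ J\ne0\}$ to $W$-space, over $\overline{\mathbf k}$, is not dense. After inverting $J$, the ideal $(g_1,\dots,g_s)$ contains a nonzero $\delta^{O(\nu^2)}$-small element of $\mathbf k[W]$.*
2. *If $W\subset Y_K$ and $P\cap\mathbf k[W]$ contains a nonzero $\delta$-small polynomial, then it contains a $\delta^{O(1)}$-small polynomial with nonzero differential.*

*Proof.* (1) Over $\mathbf k(W)$, the $g_i$ and $1-vJ$ generate the unit ideal, where $v$ is a new variable. By Kollár's effective Nullstellensatz [K], there is a representation of $1$ whose summands have degree at most $(\delta+1)^{\nu+2}$. Finding it is a linear system with $\delta^{O(\nu^2)}$ equations, whose entries are $(\delta+1)$-small elements of $\mathbf k[W]$. By Cramer's rule, a nonzero minor of maximal size clears the denominators of a solution. This minor is the required polynomial.

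(2) Among the nonzero iterated partial derivatives of the polynomial that lie in $P$, including the polynomial itself, take one of least degree. It is nonconstant, and one of its first partial derivatives lies outside $P$. Taking these derivatives multiplies the coefficient sum by at most $\delta^\delta$. ∎

**Proposition 13.** *Suppose that the elements of $F$ are $\delta_0$-small, and let $P$ be a component of $F$. For every $W\subset Y_K$, the space $N\cap LW$ is spanned by differentials of $\delta_*$-small elements of $P\cap\mathbf k[W]$, where $\delta_*=\delta_0^{\nu^{O(\nu)}}$.*

*Proof.* Let $V(\delta)\subset LY_K$ be the span of the differentials of the $\delta$-small elements of $P\cap\mathbf k[Y_K]$. Fix a sufficiently large absolute constant $\kappa$. Since $\dim LY_K=\nu$, there is $i\le\nu$ such that $\delta=\delta_0^{\nu^{\kappa i}}$ satisfies
$$V:=V(\delta)=V(\delta^{\nu^\kappa}).$$
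All polynomials constructed below are $\delta^{\nu^{O(1)}}$-small, with constants independent of $\kappa$. So those that lie in $P$ have their differentials in $V$.

Choose $\delta$-small $f_1,\dots,f_\rho\in P$ whose differentials form a basis of $V$. They are part of a regular system of parameters of $\mathcal O_{Y_K}$, so they generate a prime ideal $\mathfrak q$ there. Choose a $\rho\times\rho$ Jacobian minor $J\notin P$. Let $W_*$ be the set of the $\nu-\rho$ variables not indexing its columns. Then $V\cap LW_*=0$. The variety $\{f=0,\ J\ne0\}$ is smooth of dimension $\nu-\rho$.

*Step 1. For some $\delta_1=\delta^{\nu^{O(1)}}\ge\delta$, each $V\cap LW$ is spanned by differentials of $\delta_1$-small elements of $P\cap\mathbf k[W]$.*

Let $V'$ be the span of these differentials, and suppose $V'\subsetneq V\cap LW$. Choose $W_0\subset W$ with $LW=V'\oplus LW_0$. Then $V\cap LW_0\ne0$. So all $\rho\times\rho$ Jacobian minors in the variables outside $W_0$ vanish at $u$.

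On $\{f=0,\ J\ne0\}$, these minors define the critical locus of the projection to $W_0$-space. By generic smoothness, its image is not dense. Lemma 12 gives a $\delta_1$-small element of $P\cap\mathbf k[W_0]$ with nonzero differential. This contradicts $V'\cap LW_0=0$.

*Step 2. Every $2\delta_1$-small $g\in P\cap\mathbf k[Y_K]$ lies in $\mathfrak q$.*

The variety $\{f=0,\ t=g,\ J\ne0\}$ has dimension $|W_*|$, so its projection to $(W_*,t)$-space is not dense. Lemma 12 gives a nonzero $\delta^{\nu^{O(1)}}$-small polynomial $\chi$ with $\chi(W_*,g)\in\mathfrak q$. Write $\chi=t^e\chi_1$ with $\chi_1(W_*,0)\ne0$.

If $g\notin\mathfrak q$, then $\chi_1(W_*,g)\in\mathfrak q$, and hence $\chi_1(W_*,0)\in P$. Lemma 12(2) then gives a nonzero element of $V\cap LW_*$, a contradiction.

*Step 3. The ideals $I_W=(\mathfrak q\cap\mathcal O_W)\mathcal O$ form a $(\Delta,K)$-frame with space $V$.*

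By Step 1, choose $\delta_1$-small $g_1,\dots,g_e\in P\cap\mathbf k[W]$ whose differentials form a basis of $V\cap LW$. They generate a prime of height $e$ in $\mathcal O_W$. By Step 2, it is contained in $\mathfrak q\cap\mathcal O_W$.

Let $\mathcal J$ be the Jacobian matrix of $f$ in the variables outside $W$. The Jacobian criterion gives
$$\operatorname{ht}(\mathfrak q\cap\mathcal O_W)=\rho-\operatorname{rank}(\mathcal J\bmod\mathfrak q)\le\rho-\operatorname{rank}\mathcal J(u)=e.$$
So the $g_l$ generate $\mathfrak q\cap\mathcal O_W$. This proves cleanness and (F2).

If $W\subset Y_{K-1}$ and $\partial\in\Delta$, then $\partial g_l$ is a $2\delta_1$-small element of $P\cap\mathbf k[W\cup\partial W]$. Step 2 gives (F1). Applied to the elements of $F$, it also gives (F3).

Proposition 11 now yields $V=N_{\le K}$, and Step 1 completes the proof. ∎

To recognize consistent systems, we use a theorem of Pierce. Rank the $\partial^\alpha y_i$ lexicographically by $(|\alpha|,i,\alpha)$. A *differential kernel* of length $K$ is a field $\mathbf k(\zeta_w:w\in Y_K)$ such that each $\partial\in\Delta$ extends to a derivation from $\mathbf k(\zeta_w:w\in Y_{K-1})$ into it, sending $\zeta_w$ to $\zeta_{\partial w}$. Its *leaders* are the $w$ for which $\zeta_w$ is algebraic over $\mathbf k(\zeta_v:v<w)$.

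**Pierce's theorem** ([P, Theorem 4.3], as formulated in [GL, §2]). *If $K>0$ is even and all minimal leaders of a differential kernel have order at most $K/2$, then the $\zeta_w$ are the corresponding derivatives of a tuple in a differential field extension of $\mathbf k$.*

**Proof of Theorem 2.** Pass to disjunctive normal form, and replace each inequation $q\ne0$ by $y_0q=1$ with a new unknown $y_0$. It suffices to treat
$$\exists y\ \ F(z,y)=0,$$
where $F\subset\mathbb Z\{z\}[Y_r]$ is finite and has size at most $\delta_0$.

A *candidate* consists of the following data:

* a set $\Lambda\subset Y_K$, consisting of all derivatives of order at most $K$ of the elements of some subset of $Y_{K/2}$, with complement $\Pi=Y_K\setminus\Lambda$;
* for each $w\in\Lambda$, a polynomial $g_w$ over $\mathbb Z\{z\}$ of size at most $\delta_*$, in the variables $W_w=\{w\}\cup\{v\in\Pi:v<w\}$.

For parameter values $a$ in a differential field $\mathbf k$, consider these purely algebraic conditions on the variables $Y_K$:
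$$F=0,\qquad g_w=0,\quad\frac{\partial g_w}{\partial w}\ne0\quad(w\in\Lambda),\qquad\partial g_w=0\quad(w\in\Lambda\cap Y_{K-1},\ \partial\in\Delta).\tag{5.1}$$
Call the candidate *valid at $a$* if the solution set of (5.1) has dense projection to $\Pi$-space.

*Claim. The system $F(a,y)=0$ has a solution in a differential extension of $\mathbf k$ if and only if some candidate is valid at $a$.*

Suppose that the system is consistent. Choose a component $P$ and put $\Lambda=\operatorname{ld}N\cap Y_K$. By Theorem 1, this set has the required form. For $w\in\Lambda$, the space $N\cap LW_w$ contains a vector with nonzero $w$-coordinate. Proposition 13 therefore gives $g_w$ of size at most $\delta_*$ whose specialization lies in $P$ and has nonzero $w$-derivative at $u$. The derivatives of $u$ satisfy (5.1), and those indexed by $\Pi$ are algebraically independent over $\mathbf k$. So the candidate is valid.

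Conversely, a valid candidate has a solution $\zeta$ of (5.1), in some field extension, whose $\Pi$-coordinates are algebraically independent over $\mathbf k$. Each $\zeta_w$ with $w\in\Lambda$ is algebraic over the lower $\Pi$-coordinates. Extend each $\partial$ to $\mathbf k(\zeta_w:w\in Y_{K-1})$ by prescribing $\partial\zeta_v=\zeta_{\partial v}$ for $v\in\Pi\cap Y_{K-1}$.

For $w\in\Lambda\cap Y_{K-1}$, differentiate the identity $g_w(\zeta)=0$ and compare it with $(\partial g_w)(\zeta)=0$. Since $\partial g_w/\partial w$ is nonzero at $\zeta$, we get $\partial\zeta_w=\zeta_{\partial w}$. Thus $\zeta$ is a differential kernel with leader set $\Lambda$. Pierce's theorem gives a solution of $F$, proving the claim.

It remains to express validity. A constructible set $X\subset\mathbb A^e$ over an algebraically closed field is dense if and only if
$$\forall p_0,\dots,p_e\ \exists x\ \bigwedge_{i=0}^e\,(x+p_i\in X).$$
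Indeed, finitely many translates of a dense constructible set always meet, whereas $e+1$ general translates of a hypersurface do not.

So validity is expressed by a formula of algebraically closed fields, whose free variables are the derivatives of $z$ of order at most $\delta_*+1$. Quantifiers over algebraically closed fields can be eliminated in elementary time [H]. Do this for each candidate and output the disjunction. By the claim, the result is equivalent to $\exists y\,F=0$ in every differentially closed field.

The numbers $\nu$ and $\delta_*$, the number of candidates, and the lengths of their formulas are all bounded by a fixed number of exponentials in $B_m+\ell$. Since $B_m\le\exp_{m-1}((42nr)^2)$, the total time is $\exp_{m+O(1)}(\ell)$. ∎
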